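\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Nb}{\underline{N}}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Threshold scattering for wave maps]{Threshold scattering for wave maps and Yang--Mills fields without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We take a virial approach to threshold scattering for energy-critical geometric wave equations. For a smooth wave map $\R^{1+2}\to\Sp^2$ of degree zero and threshold energy $8\pi$, we prove that finite-time blowup in one time direction forces scattering in the other. We also prove scattering in at least one direction whenever the initial energy outside the ball of radius $R$ is $O(1/R)$. Such results were known for corotational maps. Under the same decay condition, we treat general targets and the Yang--Mills equation on $\R^{1+4}$, and we rule out elastic collisions of bubbles at rest at every energy.
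\end{abstract}

\maketitle

\section{Introduction}

Let $\M\subset\R^n$ be a compact Riemannian manifold. A \emph{wave map} is a solution $\phi:I\times\R^2\to\M$ to
\begin{equation}\label{wm}\tag{WM}
(\partial_t^2-\Delta)\phi\perp T_\phi\M .
\end{equation}
All solutions in this paper are smooth, have finite energy, and are defined on their maximal lifespan $I=(T_-,T_+)\ni0$. The energy density, momentum density, and conserved energy are
\[
e=\tfrac12|\partial_t\phi|^2+\tfrac12|\nabla\phi|^2,\qquad p=-\langle\partial_t\phi,\nabla\phi\rangle,\qquad E=\int e\,dx .
\]
The static solutions are the harmonic maps. We write $E(\M)$ for the infimum of the energies of the nonconstant ones. For $\M=\Sp^2$ there is also the conserved degree
\[
\deg\phi=\tfrac1{4\pi}\int J\,dx,\qtq{where}J=\phi\cdot(\partial_1\phi\times\partial_2\phi).
\]
A harmonic map $Q:\R^2\to\Sp^2$ of finite energy has $E(Q)=4\pi|\deg Q|$ (see \cite{EW,SU}). In particular, it is constant if its degree is zero.

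Following Sterbenz and Tataru, we say that $\phi$ \emph{scatters} forward in time if $T_+=\infty$ and the dispersive norm $S$ of \cite{ST1} is finite on $[0,\infty)$. Backward scattering is defined in the same way. The known scattering thresholds are as follows.

\begin{theorem}[Sub-threshold scattering, \cite{ST1,ST2,LO}]\label{T:sub}
Suppose that $E<E(\M)$, or that $\M=\Sp^2$, $\deg\phi=0$, and $E<8\pi$. Then $\phi$ scatters in both time directions.
\end{theorem}

The number $8\pi$ is the energy of a harmonic map of degree $1$ together with one of degree $-1$. No static solution of degree zero has this energy. Nevertheless, Theorem~\ref{T:sub} is sharp in the energy class.

\begin{theorem}[Corotational threshold solutions, \cite{Rod}]\label{T:rod}
A corotational wave map into $\Sp^2$ with degree zero and $E=8\pi$ scatters in at least one time direction. There is a finite-energy solution of this type that blows up in finite time in the other direction.
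\end{theorem}

We address the same question without symmetry. To state the result, we set
\[
\eps(R)=\int_{|x|>R}e(0,x)\,dx
\]
and introduce two decay conditions on the initial data:
\begin{gather}
\sup_{R>0}R\,\eps(R)<\infty,\label{tail}\\
\int|x|\,e(0,x)\,dx<\infty.\label{moment}
\end{gather}
The second implies the first. Both hold for Schwartz data, and also for data that decay like a harmonic map, for which $\eps(R)\lesssim R^{-2}$. Under \eqref{moment} we may define the virial
\[
Z=\int x\cdot p(0,x)\,dx .
\]

\begin{theorem}[Threshold scattering]\label{T}
Let $\phi$ be a wave map into $\Sp^2$ with $\deg\phi=0$ and $E=8\pi$.
\begin{itemize}
\item[(i)] If $\phi$ blows up in finite time in one time direction, then it is global and scatters in the other.
\item[(ii)] If \eqref{tail} holds, then $\phi$ scatters in at least one time direction.
\item[(iii)] If \eqref{moment} holds and $\phi$ does not scatter forward in time, then
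\[
0<\int_0^{T_+}\|\partial_t\phi(t)\|_{L^2}^2\,dt\leq -Z .
\]
Thus, under \eqref{moment}, $\phi$ scatters forward if $Z\geq0$ and backward if $Z\leq 0$.
\end{itemize}
\end{theorem}

Part (i) has no decay hypothesis. The case left open by Theorem~\ref{T} is that of solutions that are global in both directions and violate \eqref{tail}.

The rigidity statement behind part (ii) holds for every energy and every target.

\begin{theorem}[No elastic collisions]\label{T:elastic}
Let $\phi$ be a wave map into $\M$ obeying \eqref{tail}. If
\[
\liminf_{t\to T_+}\|\partial_t\phi(t)\|_{L^2}=\liminf_{t\to T_-}\|\partial_t\phi(t)\|_{L^2}=0,
\]
then $\phi$ is static. Moreover, any wave map obeying \eqref{tail} with $E=E(\M)$ is either static or scatters in at least one time direction.
\end{theorem}

The hypothesis on $\partial_t\phi$ covers solutions that decompose at both ends into bubbles at rest with no radiation. The bubbles may be arbitrary in number, position, and scale, and they need not be nondegenerate.

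The method also reaches above the threshold.

\begin{theorem}[Scattering above the threshold]\label{T:above}
Let $\phi$ be a wave map into $\Sp^2$ with $\deg\phi=0$ and $e(0,x)=0$ for $|x|>R$. If
\begin{equation}\label{above}
\int\frac{T\,e(0,x)-x\cdot p(0,x)}{\sqrt{T^2-|x|^2}}\,dx\leq8\pi\qtq{for some}T>R,
\end{equation}
then $\phi$ scatters forward in time. In particular, this holds if
\[
Z>0\qtq{and}E-\frac{Z^2}{4R^2E}\leq8\pi .
\]
\end{theorem}

Condition \eqref{above} allows arbitrarily large energy, since it gives little weight to outgoing waves near the circle $|x|=T$.

Finally, we consider the Yang--Mills equation
\begin{equation}\label{ym}\tag{YM}
D^\alpha F_{\alpha\beta}=0\qtq{on}I\times\R^4
\end{equation}
with a compact noncommutative structure group. The densities $e$ and $p$ for this equation are recalled in Section~\ref{S:tensor}. Let $E_{GS}$ be the least energy of a nonflat static solution. Oh and Tataru \cite{OT1,OT2} proved that topologically trivial solutions with $E<2E_{GS}$ scatter. We treat the endpoint, with scattering understood in their sense.

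\begin{theorem}[Threshold scattering for Yang--Mills fields]\label{T:YM}
Consider a topologically trivial solution to \eqref{ym} with $E=2E_{GS}$ that is not static up to gauge transformations. If \eqref{tail} holds, then it scatters in at least one time direction. If \eqref{moment} holds, then it scatters forward when $Z\geq0$ and backward when $Z\leq0$.
\end{theorem}

We now compare these results with earlier work. The study of threshold solutions by virial and modulation arguments goes back to Duyckaerts and Merle \cite{DM} and Duyckaerts and Roudenko \cite{DR}. For wave maps, Jendrej and Lawrie \cite{JL1} treated the thresholds of the $k$-equivariant classes with $k\geq2$, and Rodriguez \cite{Rod} treated $k=1$. The equivariant case of the first assertion of Theorem~\ref{T:elastic} is \cite[Proposition~1.6]{JL2}. These works need no decay condition and give a finer description of the nonscattering end, but they rely on equivariance.

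Without symmetry, the works \cite{DJKM,Gri,OT1,ST2} describe bubbling in one time direction. We are not aware of an earlier threshold or inelasticity theorem for \eqref{wm} or \eqref{ym} in this generality. For the scalar quintic wave equation on $\R^{1+3}$, a two-ended argument is used in the recent preprint \cite{Conf} to prove the rigidity conjecture of Duyckaerts, Kenig, and Merle \cite{DKM}. We do not use those results.

Our use of the localized virial identity parallels the work of Miao, Murphy, and Zheng \cite{MMZ} on the cubic NLS with a repulsive potential, which builds on \cite{DLR}. There, too, the threshold is not attained by any ground state. A localized virial identity bounds $\int\delta(t)\,dt$, where $\delta$ measures the distance to the soliton, by the size of the spatial center times the values of $\delta$ at the endpoints. The same integral controls the motion of the center, and this closes the estimate.

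In our setting the role of $\delta$ is played by $\|\partial_t\phi\|_{L^2}^2$, and the role of the size of the center by $\|x\cdot\nabla\phi\|_{L^2}$. In \cite{MMZ}, the second quantity is tied to the first by modulation analysis. For two bubbles without symmetry, such an analysis would have to track twelve parameters through several regimes. We avoid it by using a virial identity with a weight that decays like $1/(t+T)$. Its bulk term is
\[
\frac1{t+T}\Bigl|\partial_t\phi+\frac{x\cdot\nabla\phi}{t+T}\Bigr|^2,
\]
which controls both quantities at once.

The proof has three steps. First, the bubbling theorem shows that a nonscattering threshold solution comes to rest along a sequence of times. Second, at such times the weighted virial functional is almost as large as the full energy. We expand it at $t=0$ as $T\to\infty$. The terms of order one cancel, and the terms of order $1/T$ give Theorem~\ref{T}(iii). Third, if the solution comes to rest at both ends, the forward and backward terms of order $1/T$ cancel as well. The resulting bounds on $\partial_t\phi$ and $x\cdot\nabla\phi$ are enough for the ordinary localized virial identity to force $\partial_t\phi\equiv0$.

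Several ingredients are borrowed. The weighted identity comes from the Morawetz vector field used in \cite{ST2,OT1}; see \cite{KM} for its scalar counterpart. The counting of degrees in Section~\ref{S:rest} is that of \cite{LO,OT1}. Sending two vertices to infinity in opposite directions and adding the resulting inequalities is reminiscent of the Cheeger--Gromoll splitting theorem \cite{CG}. Theorem~\ref{T:above} is in the spirit of the criterion for NLS in \cite{DR2}.

The remaining sections are arranged as follows.
\begin{itemize}
\item Section~\ref{S:prelim} records the structure common to the two equations, the bubbling theorems, and the virial identities.
\item Section~\ref{S:rest} shows that nonscattering threshold solutions come to rest.
\item Section~\ref{S:impossible} shows that only static solutions can do so at both ends, and completes the proofs of the theorems. It takes one flux estimate for granted.
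\item Section~\ref{S:flux} proves that estimate.
\end{itemize}

\section{Preliminaries}\label{S:prelim}

We take $d=2$ for \eqref{wm} and $d=4$ for \eqref{ym}. Implicit constants may depend on the solution, but not on the parameters $t,T,R,A$. A \emph{solution} means a solution to either equation.

\subsection{The energy-momentum tensor}\label{S:tensor}
For \eqref{wm} and $y\in\R^2$, we set
\[
a=\partial_t\phi,\quad b(y)=y\cdot\nabla\phi,\quad
\sigma_{jk}=\langle\partial_j\phi,\partial_k\phi\rangle+\tfrac12\delta_{jk}\bigl(|\partial_t\phi|^2-|\nabla\phi|^2\bigr).
\]
For \eqref{ym} and $y\in\R^4$, we set $a_j=F_{0j}$, $b(y)_j=\sum_ky_kF_{kj}$, $|B|^2=\sum_{j<k}|F_{jk}|^2$, and
\begin{gather*}
e=\tfrac12|a|^2+\tfrac12|B|^2,\qquad p_j=-\sum_l\langle a_l,F_{jl}\rangle,\\
\sigma_{jk}=-\langle a_j,a_k\rangle+\sum_l\langle F_{jl},F_{kl}\rangle+\tfrac12\delta_{jk}\bigl(|a|^2-|B|^2\bigr).
\end{gather*}
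In both cases $b(y)$ is linear in $y$, the solution is static exactly when $a\equiv0$, and we have the conservation laws
\begin{equation}\label{conservation}
\partial_te+\dv p=0,\qquad\partial_tp+\dv\sigma=0 .
\end{equation}

\begin{lemma}\label{L:algebra}
For $|\omega|=1$ we have
\begin{equation}\label{null}
N:=e-2\,\omega\cdot p+\sigma(\omega,\omega)\geq0,\qquad\Nb:=e-\sigma(\omega,\omega)\geq0 .
\end{equation}
For $y\in\R^d$ we have
\begin{equation}\label{trace}
\tr\sigma=|a|^2,\qquad y\cdot p=-\langle a,b(y)\rangle,\qquad|b(y)|^2\leq2|y|^2e .
\end{equation}
Finally, for $|y|<1$,
\begin{equation}\label{q}
q(y):=(1-|y|^2)|a|^2+|y|^2e-2\,y\cdot p+\sigma(y,y)\geq(1-|y|^2)\,|a+b(y)|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The relations \eqref{trace} follow from the definitions. For \eqref{null}, rotate so that $\omega$ is the first basis vector. In the case of \eqref{wm},
\[
N=|\partial_t\phi+\partial_1\phi|^2,\qquad\Nb=|\partial_2\phi|^2,\qquad q(y)=|a+b(y)|^2 .
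\]
In the case of \eqref{ym},
\[
N=\sum_{l\geq2}|a_l+F_{1l}|^2,\qquad\Nb=|a_1|^2+\sum_{2\leq j<k}|F_{jk}|^2,\qquad q(y)=|a+b(y)|^2-|y\cdot a|^2 .
\]
Since $F$ is antisymmetric, $y\cdot a=y\cdot(a+b(y))$, and \eqref{q} follows.
\end{proof}

Applying \eqref{null} with $\pm\omega$ gives $|p|\leq e$ and $|\sigma(\omega,\omega)|\leq e$. From now on $\omega=x/|x|$. Integrating the first law in \eqref{conservation} over $\{s+R<|x|<R'-s,\ 0<s<t\}$ and letting $R'\to\infty$, we obtain the energy inequality
\begin{equation}\label{speed}
\int_{|x|>t+R}e(t,x)\,dx+\int_0^t\!\int_{|x|=s+R}(e-\omega\cdot p)\,dS\,ds\leq\eps(R)
\end{equation}
for $0\leq t<T_+$. Time reversal changes the signs of $a$ and $p$, and it preserves $e$, $b$, and $\sigma$.

\subsection{Bubbling}
We use the notion of scattering only through the next two results. The first is the dichotomy of Sterbenz and Tataru, which is also the starting point of \cite{LO}. We write $Q_\ell$ for the Lorentz transform of a static solution $Q$ with velocity $|\ell|<1$. On each time slice, $Q_\ell$ is the pullback of $Q$ by an orientation-preserving affine map, and $E(Q_\ell)=(1-|\ell|^2)^{-1/2}E(Q)$.

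\begin{proposition}[\cite{ST1,ST2}]\label{P:ST}
Suppose that a wave map $\phi$ does not scatter forward in time. Then there exist $t_n\to T_+$, $x_n\in\R^2$, $\lambda_n>0$, $|\ell|<1$, and a nonconstant harmonic map $Q$ of finite energy such that
\[
\phi(t_n+\lambda_nt,x_n+\lambda_nx)\to Q_\ell(t,x)\qtq{in}H^1_{\rm loc}\bigl((-\tfrac12,\tfrac12)\times\R^2\bigr).
\]
If $T_+=\infty$, then $\lambda_n=o(t_n)$. If $T_+<\infty$, then $\lambda_n=o(T_+-t_n)$ and $x_n$ converges.
\end{proposition}

For \eqref{ym}, the analogue of $J$ is the characteristic density
\[
c=\langle F_{12},F_{34}\rangle+\langle F_{13},F_{42}\rangle+\langle F_{14},F_{23}\rangle .
\]
It satisfies $|c|\leq\frac12|B|^2$. For topologically trivial solutions, $\int c\,dx=0$ at all times.

\begin{proposition}[\cite{OT1,OT2,GKS}]\label{P:OT}
Suppose that a solution to \eqref{ym} does not scatter forward in time. Then there exist $t_n,x_n,\lambda_n,\ell$ as in Proposition~\ref{P:ST} such that, after gauge transformations, the rescaled connections converge in $H^1_{\rm loc}((-\frac12,\frac12)\times\R^4)$ to $Q_\ell$. Here $Q$ is a nonflat static solution of finite energy. Any such $Q$ obeys
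\[
\text{either}\quad E(Q)\geq2E_{GS}\qtq{or}\Bigl|\int c(Q)\,dx\Bigr|=E(Q)\geq E_{GS}.
\]
\end{proposition}

\subsection{Variational analysis}
We measure how far a solution is from rest by comparing $E$ with
\[
m(t)=\int\sqrt{e^2-|p|^2}\,dx\leq E,\qtq{and we set}m_\pm=\limsup_{t\to T_\pm}m(t).
\]
We say that the solution \emph{comes to rest} at $T_\pm$ if $m_\pm=E$.

\begin{lemma}\label{L:var}
For $|y|<1$ we have
\begin{equation}\label{reverse}
\frac{e-y\cdot p}{\sqrt{1-|y|^2}}\geq\sqrt{e^2-|p|^2}.
\end{equation}
At every time,
\begin{equation}\label{rest}
\|p\|_{L^1}^2\leq2E\,(E-m)\qtq{and}E-m\leq\|p\|_{L^1}\leq\sqrt{2E}\,\|a\|_{L^2}.
\end{equation}
For wave maps we also have
\begin{equation}\label{area}
\sqrt{e^2-|p|^2}\geq|\partial_1\phi\wedge\partial_2\phi| .
\end{equation}
\end{lemma}

\begin{proof}
The first inequality follows from
\[
(e-|y||p|)^2-(1-|y|^2)(e^2-|p|^2)=(|y|e-|p|)^2 .
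\]
For \eqref{rest}, we use $\frac{|p|^2}{2e}\leq e-\sqrt{e^2-|p|^2}\leq|p|\leq\sqrt{2e}\,|a|$ and Cauchy--Schwarz.

For \eqref{area}, rotate so that $p=(p_1,0)$ at the point in question. Let $\alpha_\pm=|\partial_t\phi\pm\partial_1\phi|$ and $\beta=|\partial_2\phi|$. Then $e\mp p_1=\frac12(\alpha_\pm^2+\beta^2)$, and so
\[
e^2-|p|^2=\tfrac14(\alpha_+^2+\beta^2)(\beta^2+\alpha_-^2)\geq\tfrac14\beta^2(\alpha_++\alpha_-)^2\geq|\partial_1\phi|^2|\partial_2\phi|^2 .\qedhere
\]
\end{proof}

\subsection{Virial identities}
Fix a smooth $\psi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
\[
P_R(t)=\int\psi\bigl(\tfrac{|x|}R\bigr)\,x\cdot p(t,x)\,dx .
\]
By \eqref{conservation}, \eqref{trace}, and $|\sigma(\omega,\omega)|\leq e$, we have the localized virial identity
\begin{equation}\label{virial}
\tfrac{d}{dt}P_R=\int\psi\bigl(\tfrac{|x|}R\bigr)|a|^2\,dx+O\Bigl(\int_{|x|>R}e\,dx\Bigr).
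\end{equation}

For the weighted version, let $T>0$. On the cone $|x|<t+T$ we put
\[
\tau=\sqrt{(t+T)^2-|x|^2},\qquad y=\frac x{t+T},\qquad w_T=\frac{(t+T)e-x\cdot p}{\tau}=\frac{e-y\cdot p}{\sqrt{1-|y|^2}} .
\]

\begin{lemma}[Weighted virial identity]\label{L:weighted}
For $0<\rho<T$ and $0\leq t<T_+$,
\begin{equation}\label{weighted}
\int_{|x|<t+\rho}w_T(t)\,dx+\int_0^t\!\int_{|x|<s+\rho}D_T\,dx\,ds=\int_{|x|<\rho}w_T(0)\,dx+\Phi(T,\rho;t).
\end{equation}
Here the bulk term $D_T$ does not depend on $\rho$ and obeys
\begin{equation}\label{bulk}
D_T(t,x)\geq\frac1{t+T}\Bigl|a+\frac{b(x)}{t+T}\Bigr|^2 .
\end{equation}
With $U=T-\rho$ and $V=2s+T+\rho$, the flux is
\begin{equation}\label{flux}
\Phi(T,\rho;t)=\frac12\int_0^t\!\int_{|x|=s+\rho}\Bigl[\sqrt{\tfrac VU}\,N+\sqrt{\tfrac UV}\,\Nb\Bigr]\,dS\,ds .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{conservation} and \eqref{trace},
\[
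\partial_t\bigl[(t+T)e-x\cdot p\bigr]+\dv\bigl[(t+T)p-\sigma x\bigr]=e-|a|^2 .
\]
Let $W=\tau^{-1}[(t+T)p-\sigma x]$. As $\partial_t\tau^{-1}=-(t+T)\tau^{-3}$ and $\nabla\tau^{-1}=x\tau^{-3}$, we find
\begin{align*}
\partial_tw_T+\dv W&=-\tau^{-3}\bigl[\tau^2(|a|^2-e)+(t+T)^2e-2(t+T)\,x\cdot p+\sigma(x,x)\bigr]\\
&=-(t+T)^2\tau^{-3}q(y)=:-D_T .
\end{align*}
By \eqref{q}, $D_T\geq\tau^{-1}|a+b(y)|^2$. This gives \eqref{bulk}, because $\tau\leq t+T$.

We now integrate over $\{|x|<s+\rho,\ 0<s<t\}$. The lateral boundary contributes the integral of
\[
w_T-\omega\cdot W=\tau^{-1}\bigl[(s+T)(e-\omega\cdot p)+|x|\bigl(\sigma(\omega,\omega)-\omega\cdot p\bigr)\bigr].
\]
The two inner brackets equal $\frac12(N+\Nb)$ and $\frac12(N-\Nb)$, respectively. On $|x|=s+\rho$ we have $s+T+|x|=V$, $s+T-|x|=U$, and $\tau=\sqrt{UV}$. This yields \eqref{flux}.
\end{proof}

\section{Nonscattering solutions come to rest}\label{S:rest}

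\begin{proposition}\label{P:rest}
Consider a solution that does not scatter forward in time.
\begin{itemize}
\item[(a)] For wave maps into $\M$, we have $m_+\geq E(\M)$.
\item[(b)] For wave maps of degree zero into $\Sp^2$, we have $m_+\geq8\pi$. If in addition $E=8\pi$ and $T_+<\infty$, then $\eps(R)\lesssim R^{-2}$.
\item[(c)] For topologically trivial solutions to \eqref{ym} with $E=2E_{GS}$, we have $m_+=E$.
\end{itemize}
\end{proposition}

\begin{proof}
We apply Proposition~\ref{P:ST} or \ref{P:OT}. By Fubini's theorem, there are a subsequence and a time $s\in(-\frac12,\frac12)$ at which the rescaled solutions and their first derivatives converge in $L^2_{\rm loc}(\R^d)$. For \eqref{ym}, the curvatures then converge in $L^2_{\rm loc}(\R^4)$ as well, by the embedding $H^1_{\rm loc}(\R^4)\subset L^4_{\rm loc}$.

Let $s_n=t_n+\lambda_ns$, so that $s_n\to T_+$. Let $B_n^L$ be the ball with center $x_n$ and radius $L\lambda_n$. The densities used below all have scale-invariant integrals. Their integrals over $B_n^L$ at time $s_n$ therefore converge to the corresponding integrals for $Q_\ell(s)$ over $\{|x|<L\}$. We write $o_L(1)$ for quantities that vanish as $L\to\infty$.

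(a) The map $Q$ extends to a harmonic map on the sphere and is weakly conformal \cite{SU}. Its area thus equals $E(Q)$, and so does the area of $Q_\ell(s)$. By \eqref{area},
\[
m_+\geq\lim_{n\to\infty}\int_{B_n^L}|\partial_1\phi\wedge\partial_2\phi|(s_n)\,dx=E(Q)-o_L(1).
\]
Letting $L\to\infty$ gives $m_+\geq E(\M)$.

(b) As $Q$ is nonconstant, $\deg Q\neq0$. Let $k=\sgn\deg Q$, so that
\begin{equation}\label{degree}
\lim_{n\to\infty}k\int_{B_n^L}J(s_n)\,dx\geq4\pi-o_L(1).
\end{equation}
Since $\int J\,dx=0$, the complement of $B_n^L$ carries the opposite amount of $J$. By \eqref{area},
\[
m(s_n)\geq\int|J(s_n)|\,dx\geq2\Bigl|\int_{B_n^L}J(s_n)\,dx\Bigr| ,
\]
and hence $m_+\geq8\pi$.

Now suppose that $E=8\pi$ and $T_+<\infty$. We have
\[
e+kJ=\tfrac12|\partial_t\phi|^2+\tfrac12|\partial_1\phi-k\,\phi\times\partial_2\phi|^2\geq0,
\]
and similarly $e\geq kJ$. At time $s_n$, it follows that
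\[
\int_{\R^2\setminus B_n^L}(e+kJ)\,dx=8\pi-\int_{B_n^L}(e+kJ)\,dx\leq8\pi-2k\int_{B_n^L}J\,dx .
\]
The balls $B_n^L$ shrink to a point as $n\to\infty$. By \eqref{degree}, for large $R_0$ we obtain
\begin{equation}\label{bogomolny}
\lim_{n\to\infty}\int_{|x|>R_0}(e+kJ)(s_n)\,dx=0 .
\end{equation}

The initial energy in a ball of fixed radius tends to zero as its center tends to infinity. By the small energy theory \cite{Tao,Tat} and finite speed of propagation, $\phi$ therefore extends smoothly to $t=T_+$ on $\{|x|>R_0\}$, after increasing $R_0$. By \eqref{bogomolny}, in this region $\partial_t\phi(T_+)=0$ and $\phi(T_+)$ is holomorphic or antiholomorphic. As its energy is finite, $\phi(T_+)$ extends smoothly across the point at infinity \cite{SU}. Thus $e(T_+,x)\lesssim|x|^{-4}$ for large $|x|$. The energy inequality, applied backward from $T_+$, now gives
\[
\eps(R+T_+)\leq\int_{|x|>R}e(T_+,x)\,dx\lesssim R^{-2}
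\]
for large $R$, as claimed.

(c) We claim that
\begin{equation}\label{magnetic}
\liminf_{n\to\infty}\tfrac12\int|B(s_n)|^2\,dx\geq2E_{GS}.
\end{equation}
If $|\int c(Q)\,dx|\geq E_{GS}$, this follows as in (b) from $\int c\,dx=0$ and $|c|\leq\frac12|B|^2$. Otherwise $E(Q)\geq2E_{GS}$. Since $E(Q_\ell)\leq E=2E_{GS}$, we must then have $\ell=0$. The energy of $Q$ is purely magnetic, so \eqref{magnetic} holds in this case too.

By \eqref{magnetic} and conservation of energy, $\|a(s_n)\|_{L^2}\to0$. Now \eqref{rest} gives $m_+=E$.
\end{proof}

\section{Impossibility of rest at both ends}\label{S:impossible}

In Sections~\ref{S:basic}--\ref{S:two}, we consider a solution to either equation that obeys \eqref{tail}. Its energy is arbitrary. We will use the following estimate, which is proved in Section~\ref{S:flux}.

\begin{proposition}[Flux estimate]\label{P:flux}
For all $T>0$ and $0\leq t<T_+$,
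\[
\Phi\bigl(T,\tfrac T2;t\bigr)\leq7\sum_{j\geq0}3^j\,\eps\bigl(4^j\tfrac T2\bigr).
\]
\end{proposition}

\subsection{The basic inequality}\label{S:basic}
We collect the error terms in
\[
\eta(T)=\sum_{j\geq0}3^j\eps\bigl(4^j\tfrac T2\bigr)+\frac1{T^2}\int_{|x|<T/2}|x|^2e(0,x)\,dx .
\]
The last integral is at most $\int_0^{T/2}2R\,\eps(R)\,dR$, and $\sum_j(3/4)^j<\infty$. Under \eqref{moment} we also have $R\,\eps(R)\to0$ as $R\to\infty$. Therefore
\begin{equation}\label{eta}
T\eta(T)\lesssim1\ \text{ under \eqref{tail}},\qquad\lim_{T\to\infty}T\eta(T)=0\ \text{ under \eqref{moment}}.
\end{equation}
We also set $Z_T=\int_{|x|<T/2}x\cdot p(0,x)\,dx$.

\begin{lemma}\label{L:basic}
If the solution comes to rest at $T_+$, then for all $T>0$,
\begin{equation}\label{basic}
\int_0^{T_+}\!\!\int_{|x|<t+T/2}\frac{T}{t+T}\Bigl|a+\frac{b(x)}{t+T}\Bigr|^2dx\,dt\leq-Z_T+CT\eta(T).
\end{equation}
\end{lemma}

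\begin{proof}
We use \eqref{weighted} with $\rho=T/2$. By \eqref{reverse} and \eqref{speed},
\[
\int_{|x|<t+T/2}w_T(t)\,dx\geq m(t)-\eps\bigl(\tfrac T2\bigr).
\]
For $|x|<T/2$, we have $(1-|x|^2/T^2)^{-1/2}=1+O(|x|^2/T^2)$. Since $|p|\leq e$, this gives
\[
\int_{|x|<T/2}w_T(0)\,dx\leq E-\frac{Z_T}T+C\eta(T).
\]
By Proposition~\ref{P:flux}, the flux is at most $7\eta(T)$. Hence
\[
\int_0^t\!\int_{|x|<s+T/2}D_T\,dx\,ds\leq E-m(t)-\frac{Z_T}T+C\eta(T).
\]
We let $t\to T_+$ along a sequence on which $m(t)\to E$, multiply by $T$, and use \eqref{bulk}.
\end{proof}

\subsection{If the solution comes to rest in the future, then $Z\leq0$}

\begin{proposition}\label{P:one}
If \eqref{moment} holds and the solution comes to rest at $T_+$, then
\[
\int_0^{T_+}\|a(t)\|_{L^2}^2\,dt\leq-Z .
\]
\end{proposition}

\begin{proof}
Let $T\to\infty$ in \eqref{basic}. The integrand, extended by zero, tends pointwise to $|a|^2$. By \eqref{eta}, the right-hand side tends to $-Z$. Fatou's lemma gives the result.
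\end{proof}

\subsection{If the solution comes to rest at both ends, then it is static}\label{S:two}

\begin{proposition}\label{P:two}
If the solution comes to rest at both $T_+$ and $T_-$, then $a\equiv0$.
\end{proposition}

Under \eqref{moment}, this follows from Proposition~\ref{P:one} and time reversal. Under \eqref{tail} alone we need a second virial argument. The next lemma controls its boundary terms.

\begin{lemma}\label{L:size}
Under the hypothesis of Proposition~\ref{P:two}, we have $a\in L^2(I\times\R^d)$. Moreover, for all $T>0$,
\begin{equation}\label{size}
\|b(x)\|_{L^2(\Omega_T)}\lesssim T,\qtq{where}\Omega_T=\bigl\{(t,x):t\in I,\ |t|\leq T,\ |x|<\tfrac T2\bigr\}.
\end{equation}
\end{lemma}

\begin{proof}
We apply \eqref{basic} to the solution and to its time reversal, and add the results. Time reversal changes the sign of $Z_T$, so these terms cancel. By \eqref{eta},
\begin{equation}\label{sum}
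\int_I\int_{|x|<|t|+T/2}\frac T{|t|+T}\Bigl|a+\sgn(t)\frac{b(x)}{|t|+T}\Bigr|^2dx\,dt\lesssim1
\end{equation}
uniformly in $T$. Letting $T\to\infty$, we obtain $a\in L^2(I\times\R^d)$ from Fatou's lemma. On $\Omega_T$, the weight in \eqref{sum} is at least $\frac12$, and
\[
|b(x)|\leq2T\Bigl|a+\sgn(t)\frac{b(x)}{|t|+T}\Bigr|+2T|a| .
\]
This proves \eqref{size}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:two}]
Fix $A\geq4$. Let $T$ be large, in particular larger than the modulus of any finite endpoint of $I$, and put $R=AT$. We claim that there are times $t_\pm=t_\pm(T)\in I\cap[-2T,2T]$ such that
\begin{equation}\label{ends}
t_\pm\to T_\pm\qtq{and}P_R(t_\pm)\to0\qtq{as}T\to\infty .
\end{equation}
By symmetry, it suffices to find $t_+$.

Suppose first that $T_+<\infty$. By \eqref{rest}, $\|p(t)\|_{L^1}\to0$ along a sequence $t\to T_+$. As $|P_R(t)|\leq2R\|p(t)\|_{L^1}$, we may take for $t_+$ a sufficiently late term of this sequence.

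Suppose next that $T_+=\infty$. The set $[T,2T]\times\{|x|<2R\}$ lies in $\Omega_{4R}$. By \eqref{trace}, Cauchy--Schwarz, and \eqref{size},
\[
\frac1T\int_T^{2T}|P_R(t)|\,dt\leq\frac1T\|a\|_{L^2([T,2T]\times\R^d)}\|b(x)\|_{L^2(\Omega_{4R})}\lesssim A\,\|a\|_{L^2([T,2T]\times\R^d)} .
\]
The right-hand side tends to zero as $T\to\infty$, since $a\in L^2(I\times\R^d)$. We may therefore choose $t_+\in[T,2T]$ satisfying \eqref{ends}.

For $t\in I$ with $|t|\leq2T$, the energy inequality and \eqref{tail} give
\[
\int_{|x|>R}e(t,x)\,dx\leq\eps\bigl(\tfrac R2\bigr)\lesssim\frac1{AT}.
\]
Integrating \eqref{virial} over $[t_-,t_+]$, we obtain
\[
\int_{t_-}^{t_+}\!\int_{|x|<AT}|a|^2\,dx\,dt\leq P_R(t_+)-P_R(t_-)+\frac CA .
\]
Letting $T\to\infty$ yields $\|a\|_{L^2(I\times\R^d)}^2\leq C/A$. As $A$ is arbitrary, $a\equiv0$.
\end{proof}

\subsection{Conclusion}
We now assemble the proofs of the theorems.

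\begin{proof}[Proof of Theorem~\ref{T}]
By Proposition~\ref{P:rest}(b), $\phi$ comes to rest in each direction in which it does not scatter. Also, $\partial_t\phi$ cannot vanish identically on a time interval. Otherwise $\phi$ would be a harmonic map of degree zero there, and hence $E=0$. Parts (ii) and (iii) now follow from Propositions~\ref{P:two} and \ref{P:one}, respectively.

For (i), we may assume that $T_+<\infty$. Then \eqref{tail} holds by Proposition~\ref{P:rest}(b). By (ii), $\phi$ scatters in some direction, which must be the backward one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:elastic}]
By \eqref{rest}, the hypothesis on $\partial_t\phi$ implies that $\phi$ comes to rest at both ends. By Proposition~\ref{P:rest}(a), the same is true if $E=E(\M)$ and $\phi$ scatters in neither direction. In both cases, Proposition~\ref{P:two} shows that $\phi$ is static.
\end{proof}

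\begin{proof}[Proof of Theorem~\ref{T:YM}]
By Proposition~\ref{P:rest}(c), the solution comes to rest in each direction in which it does not scatter. If $a$ vanishes on a time interval, then the solution is static there, and hence everywhere by uniqueness. The two assertions follow from Propositions~\ref{P:two} and \ref{P:one}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:above}]
Choose $\rho\in(R,T)$. By \eqref{speed}, $e(t,x)=0$ for $|x|>t+R$, so the flux in \eqref{weighted} vanishes. By \eqref{reverse} and \eqref{above},
\[
m(t)+\int_0^t\!\int_{|x|<s+\rho}D_T\,dx\,ds\leq8\pi\qtq{for}0\leq t<T_+ .
\]
Suppose that $\phi$ does not scatter forward. Then $m_+\geq8\pi$ by Proposition~\ref{P:rest}(b), and so $D_T=0$. By \eqref{bulk}, $(t+T)\partial_t\phi+x\cdot\nabla\phi=0$ on $[0,T_+)\times\R^2$. It follows that
\[
\phi(t,x)=\phi\bigl(0,\tfrac{Tx}{t+T}\bigr),\qtq{and hence}|\nabla_{t,x}\phi|\lesssim(t+T)^{-1}.
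\]
In Proposition~\ref{P:ST} we have $\lambda_n/(t_n+T)\to0$. The limit $Q_\ell$ is therefore constant, which is a contradiction.

For the last assertion, take $T=2R^2E/Z$. Then $T\geq2R$, because $Z\leq RE$. For $|y|\leq\frac12$, we have $(1-|y|^2)^{-1/2}\leq1+\frac23|y|^2$ and $0\leq e-y\cdot p\leq\frac32e$. The left-hand side of \eqref{above} is thus at most
\[
E-\frac ZT+\frac{R^2E}{T^2}=E-\frac{Z^2}{4R^2E}.\qedhere
\]
\end{proof}

We close this section with a comment on \eqref{tail}. The error $\eta(T)$ competes with a main term of size $1/T$, so the argument above does not tolerate slower decay. Removing \eqref{tail} would require showing that a solution which comes to rest at both ends has this decay automatically. Proposition~\ref{P:rest}(b) does so for threshold maps into $\Sp^2$ when one end is finite. We have not done so when $I=\R$.

\section{Flux analysis}\label{S:flux}

It remains to prove Proposition~\ref{P:flux}. The weight in front of $N$ in \eqref{flux} grows like $\sqrt{s/T}$, so \eqref{speed} does not suffice. We compare instead with the weighted identity for the earlier vertex $-4T$, in which the same cone contributes with a favorable sign. Throughout this section we fix $t\in[0,T_+)$ and abbreviate
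\[
\Phi_T=\Phi\bigl(T,\tfrac T2;t\bigr).
\]

\begin{lemma}[Recursion]\label{L:recursion}
For all $T>0$, we have $\Phi_T\leq3\Phi_{4T}+7\eps(\frac T2)$.
\end{lemma}

\begin{proof}
We write \eqref{weighted} with $4T$ in place of $T$, once for $\rho=2T$ and once for $\rho=T/2$, and subtract. Both $w_{4T}$ and $D_{4T}$ are nonnegative in the region between the two cones. Moreover, $w_{4T}(0,x)\leq\sqrt3\,e(0,x)$ for $|x|\leq2T$. Hence
\begin{equation}\label{shell}
\Phi\bigl(4T,\tfrac T2;t\bigr)\leq\Phi_{4T}+\int_{T/2<|x|<2T}w_{4T}(0)\,dx\leq\Phi_{4T}+\sqrt3\,\eps\bigl(\tfrac T2\bigr).
\end{equation}

We next compare the two fluxes through the cone $|x|=s+T/2$. In \eqref{flux}, the pairs $(U,V)$ for the parameters $T$ and $4T$ are
\[
\bigl(\tfrac T2,\,2s+\tfrac{3T}2\bigr)\qtq{and}\bigl(\tfrac{7T}2,\,2s+\tfrac{9T}2\bigr),
\]
respectively. The weight of $N$ in $\Phi_T$ is therefore at most $\sqrt7<3$ times its weight in $\Phi(4T,\frac T2;t)$. The other term in the integrand of $\Phi_T$ is at most
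\[
\tfrac12\Nb\leq\tfrac12(N+\Nb)=e-\omega\cdot p .
\]
By \eqref{null} and \eqref{speed}, we conclude that
\[
\Phi_T\leq3\,\Phi\bigl(4T,\tfrac T2;t\bigr)+\eps\bigl(\tfrac T2\bigr).
\]
Inserting \eqref{shell} and using $3\sqrt3+1<7$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:flux}]
Iterating Lemma~\ref{L:recursion} gives
\[
\Phi_T\leq7\sum_{j=0}^{n-1}3^j\eps\bigl(4^j\tfrac T2\bigr)+3^n\Phi_{4^nT}.
\]
When $4^nT\geq t$, the weights in $\Phi_{4^nT}$ obey $1\leq V/U\leq7$. By \eqref{speed} and \eqref{tail}, we then have
\[
3^n\Phi_{4^nT}\leq3^{n}\sqrt7\,\eps\bigl(4^n\tfrac T2\bigr)\lesssim T^{-1}\bigl(\tfrac34\bigr)^n .
\]
The proposition follows on letting $n\to\infty$.
\end{proof}

\end{document}
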